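\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cov}{covol}
\allowdisplaybreaks

\begin{document}
\title[The Duffin--Schaeffer problem on convex surfaces]{The Duffin--Schaeffer problem on convex surfaces: an asymptotic formula without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathcal M$ be a smooth hypersurface in $\R^n$, $n\ge3$, with definite second fundamental form, for example the unit sphere in $\R^3$. Let $\psi:\mathbb N\to[0,1/2]$ be any function with $\sum\psi(q)^n=\infty$. We prove that almost every point of $\mathcal M$ has infinitely many simultaneous approximations $a/q$ with error less than $\psi(q)/q$, and we count them with a power-saving error term. No monotonicity or extra divergence is assumed, so the denominators may be restricted to an arbitrary set. The main case is $n=3$, where we need a mean square estimate for overlaps that loses only a constant factor. It is proved using lattice duality, a Margulis function and the Remez inequality.
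\end{abstract}
\maketitle

\section{Introduction and statement of results}

Given $\psi:\mathbb N\to[0,1/2]$ and $\alpha\in\R^n$, consider the inequality
\begin{equation}\label{ineq}
\max_{1\le i\le n}\Big|\alpha_i-\frac{a_i}{q}\Big|<\frac{\psi(q)}q,\qquad a\in\Z^n,\ q\in\mathbb N .
\end{equation}
For monotonic $\psi$, Khintchine's theorem says that \eqref{ineq} has infinitely many solutions for almost all or almost no $\alpha$, according as $\sum\psi(q)^n$ diverges or converges. Much of metric number theory has grown from two attempts to extend this result.

The first is to allow arbitrary $\psi$. For $n=1$ this leads to the conjecture of Duffin and Schaeffer \cite{DS}, proved by Koukoulopoulos and Maynard \cite{KM}. Aistleitner, Borda and Hauke \cite{ABH} found the asymptotic number of reduced solutions, by showing that the approximation sets are asymptotically independent on average. Koukoulopoulos, Maynard and Yang \cite{KMY} then obtained an almost optimal error term. For $n\ge2$ monotonicity was removed by Gallagher \cite{Ga}, and by Pollington and Vaughan \cite{PV} when each $a_i$ must be coprime to $q$.

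The second is to confine $\alpha$ to a curved submanifold. After the work of Beresnevich, Dickinson and Velani \cite{BDV}, Vaughan and Velani \cite{VV}, Beresnevich \cite{Be}, Beresnevich and Yang \cite{BY}, and Beresnevich and Datta \cite{BD}, Khintchine's theorem is known on every non-degenerate manifold. Dodson, Rynne and Vickers \cite{DRV} proved an asymptotic formula under curvature conditions. All these results concern monotonic $\psi$. For arbitrary $\psi$ there are convergence theorems \cite{BVVZ,Hu2,Si}, but we know of no divergence theorem in the literature for any curved surface in $\R^3$. On affine hyperplanes the divergence statement can fail \cite{Ra}.

Here we make both extensions at once. Let $S(Q,\alpha)$ be the number of solutions of \eqref{ineq} with $q\le Q$. Let $S^*(Q,\alpha)$ count those with $\gcd(a_1,\dots,a_n,q)=1$. Put
\[
\Psi(Q)=\sum_{q\le Q}(2\psi(q))^n,\qquad \Psi^*(Q)=\sum_{q\le Q}(2\psi(q))^n\prod_{p\mid q}(1-p^{-n})\asymp\Psi(Q).
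\]

\begin{thm}\label{th1}
Let $n\ge3$. There is $c=c(n)>0$ with the following property. Let $\mathcal M\subset\R^n$ be a $C^\infty$ hypersurface whose second fundamental form is definite almost everywhere. Let $\psi:\mathbb N\to[0,1/2]$ satisfy $\sum\psi(q)^n=\infty$. Then for almost all $\alpha\in\mathcal M$, as $Q\to\infty$,
\[
S(Q,\alpha)=\Psi(Q)+O\big(\Psi(Q)^{1-c}\big),\qquad S^*(Q,\alpha)=\Psi^*(Q)+O\big(\Psi(Q)^{1-c}\big).
\]
\end{thm}

If the series converges, there are almost surely only finitely many solutions, by \eqref{mean} below. So Khintchine's dichotomy holds on $\mathcal M$ for every $\psi$. The points $a/q$ are not required to lie on $\mathcal M$. For instance, for almost every $\alpha$ on the unit sphere in $\R^3$,
\[
\#\{m\le N:\ \|m^2\alpha\|<m^{-1/3}\}=(8+o(1))\log N,
\]
where $\|\cdot\|$ is the sup-norm distance to the nearest integer point. Our $c$ is very small, and one expects that any $c<1/2$ is admissible. We do not treat planar curves, saddle surfaces, or coordinatewise coprimality.

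As in \cite{ABH}, the asymptotic formula comes from independence on average. Let $\Sigma\subset\R^n$ be the smooth boundary of a convex body, with positive curvature everywhere, and let $\sigma$ be its normalized surface measure.

\begin{thm}\label{th2}
Let $n\ge3$. There are $c,C>0$, depending only on $n$, with the following property. Let $\phi\ge0$ be a Schwartz function with $\phi(y)\le(1+|y|)^{-C}$ and with $\hat\phi$ supported in the unit ball. For each $q$ in a finite set $\mathcal Q\subset\mathbb N$ let $M_q\in\{2,4,8,\dots\}$ satisfy $M_q^n\le q^{1+c}$. Put
\[
F_q(x)=\sum_{a\in\Z^n}\phi\big(M_q(qx-a)\big),\qquad V=2+\sum_{q\in\mathcal Q}M_q^{-n}.
\]
Then
\[
\int_\Sigma\Big(\sum_{q\in\mathcal Q}\big(F_q-\hat\phi(0)M_q^{-n}\big)\Big)^2d\sigma\ll_\Sigma V^{2-c}.
\]
\end{thm}

To see the difficulty, take $q,r\asymp Q$ and $M_q=M_r=M\asymp Q^{1/n}$. The normalized overlap $M^{2n}\int F_qF_r\,d\sigma$ has about $M^{2n}$ Fourier terms, typically of size $(QM)^{-(n-1)/2}$. The triangle inequality suffices for $n\ge5$, and nearly suffices for $n=4$. For $n=3$ it fails by a factor $M^2$. We instead estimate the mean square of the error over all $q,r$. The bound available by counting is of exactly the order required, so for slowly divergent series not even a logarithm may be lost.

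Three ideas are taken from earlier work. We count rational points in boxes tangent to the manifold, as in \cite{BVVZ,BY}. We pass repeatedly between a counting problem and its dual, as in Huang's bootstrapping method \cite{Hu1}. We also use the height functions of Eskin, Margulis and Mozes \cite{EMM}.

Section~\ref{s2} deduces Theorem~\ref{th1} from Theorem~\ref{th2}. Section~\ref{s3} bounds overlaps by a counting function. Section~\ref{s4} reduces Theorem~\ref{th2} to four propositions, which are proved in Sections~\ref{s5}--\ref{s8}.

Throughout, $e(y)=e^{2\pi iy}$, and $q\sim Q$ means $Q\le q<2Q$. The positive constants $c,C$ may change from line to line, and $\eps>0$ is arbitrarily small. Implied constants may depend on $\Sigma$ and $\eps$. The interval $3I$ is concentric with $I$ and three times as long.

\section{Proof of Theorem \ref{th1}}\label{s2}

Almost every point of $\mathcal M$ has a neighbourhood that extends to a closed hypersurface $\Sigma$ as above. So we may assume $\mathcal M=\Sigma$.

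We first record some standard facts. Let $\n_x$ be the outer unit normal at $x\in\Sigma$. For $\xi\ne0$ let $x_\xi$ be the point with normal $\xi/|\xi|$, and let $H(\xi)=\xi\cdot x_\xi$. Then $\nabla H(\xi)=x_\xi$. The Hessian $H''(\xi)$ has kernel $\R\xi$, and its other eigenvalues are positive and $\asymp1/|\xi|$. By stationary phase \cite[\S1.2]{So}, for $|\xi|\ge1/2$,
\begin{equation}\label{sp}
\hat\sigma(\xi):=\int e(\xi\cdot x)\,d\sigma=w(\xi)e(H(\xi))+\overline{w(-\xi)}\,e(-H(-\xi)),
\end{equation}
where $\partial^jw(\xi)\ll_j|\xi|^{-(n-1)/2-|j|}$. For fixed $\omega\in C_c^\infty(\R^n\setminus0)$, $q,Z\ge1$ and any $A$,
\begin{equation}\label{wave}
\sum_{\zeta\in\Z^n}\omega(\zeta/Z)e(qH(\zeta))\ll_A Z^{\frac{n+1}2}q^{-\frac{n-1}2}\sum_{a\in\Z^n}\big(1+Z\dist(a,q\Sigma)\big)^{-A}.
\end{equation}
Indeed, for large $qZ$ stationary phase writes the summand as a finite sum of terms $(qZ)^{(n-1)/2}\omega_1(\zeta/Z)\hat\sigma_1(q\zeta)$. Here $\sigma_1$ is a small smooth piece of $\sigma$, and $\omega_1$ is uniformly smooth. Poisson summation then gives \eqref{wave}.

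Let $N(q,\Delta)=\#\{a\in\Z^n:\dist(a,q\Sigma)\le\Delta\}$. Fix a Schwartz function $\phi_0\ge0$ which is at least $1$ on the ball of radius $2$, with $\hat\phi_0$ supported in the unit ball. For $n=3$ and $\Delta\le1$, integrating $\sum_a\phi_0((qx-a)/\Delta)$ gives
\begin{equation}\label{landau}
N(q,\Delta)\ll\Delta q^2\sum_{\zeta\in\Z^3}\hat\phi_0(\Delta\zeta)\hat\sigma(q\zeta),
\qquad\text{and so}\qquad N(q,\Delta)\ll\Delta q^2+q^{3/2}.
\end{equation}
The second bound follows from \eqref{sp} for $\Delta\ge q^{-1/2}$, and then by monotonicity in $\Delta$. Also for $n=3$, uniformly in $\theta\in\R$ and $a\in\R^3$,
\begin{equation}\label{band}
\sigma\{x:|\xi\cdot x-\theta|\le\Delta\}\ll\Delta/|\xi|,\qquad
\sigma\{x:|\n_x\cdot(a-qx)|\le\Delta\}\ll\Delta/q .
\end{equation}
The first bound holds because the only critical points of a linear function on $\Sigma$ are a non-degenerate maximum and minimum. The second is the first applied to the polar surface.

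Let $\mathcal A_q=\{x:\|qx\|<\psi(q)\}$. Smooth its indicator at relative scale $\theta$ and use \eqref{sp}. Writing $\psi=\psi(q)$, this gives $\sigma(\mathcal A_q)=(2\psi)^n(1+O(\theta+(\theta\psi)^{-(n+1)/2}q^{-(n-1)/2}))$. We use this for $\psi\ge q^{-2/5}$, and enlarge smaller $\psi$ to $q^{-2/5}$. Thus
\begin{equation}\label{mean}
\sigma(\mathcal A_q)=(2\psi(q))^n\big(1+O(q^{-c})\big)+O(q^{-6/5}).
\end{equation}
Fix $Q$ with $\Psi=\Psi(Q)\ge2$. Splitting the sum at $q=\Psi$, we get $\int S\,d\sigma=\Psi+O(\Psi^{1-c})$.

Let $K\ge2$ be an integer. For each integer $j\in[K,2K]$, convolve the indicator of $[-j-\sqrt K,j+\sqrt K]^n$ with $(1+CK^{-1/2})\phi_0/\hat\phi_0(0)$. The result $\phi_j$ is at least $1$ on $[-j,j]^n$, and it has integral $(2j)^n(1+O(K^{-1/2}))$. For $\psi(q)>0$ choose the power of two $M_q$ with $M_q\psi(q)\sim K$. With $j=\lceil M_q\psi(q)\rceil$, the function $F_q$ built from $\phi_j$ majorizes $1_{\mathcal A_q}$.

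The $q$ with $M_q^n>q^{1+c}$ have total measure $O(K^n)$, by \eqref{mean}. To the others we apply Theorem~\ref{th2}, separately for each $j$, after dividing $\phi_j$ by $CK^C$. This gives
\[
\int\max(S-\Psi,0)\,d\sigma\ll K^{-1/2}\Psi+K^C\Psi^{1-c}.
\]
Take $K$ to be a small power of $\Psi$. Together with the formula for the mean, we obtain
\begin{equation}\label{L1}
\int|S-\Psi|\,d\sigma\ll(1+\Psi)^{1-c},
\end{equation}
uniformly in $\psi$ and $Q$.

By M\"obius inversion $S^*=\sum_d\mu(d)S_d$, where $S_d$ counts the $q\le Q/d$ with $\|qx\|<\psi(dq)/d$. Comparing caps around each rational point shows that $\sigma\{\|qx\|<\psi/d\}\ll d^{1-n}\sigma\{\|qx\|<\psi\}$. Hence $\int S_d\,d\sigma\ll\Psi/d^2$. Use this when $d$ exceeds a small power of $\Psi$, and use \eqref{L1} otherwise. Then \eqref{L1} follows for $S^*-\Psi^*$ too.

Finally choose $Q_k$ with $\Psi(Q_k)=k^{4/c}+O(1)$. By \eqref{L1}, the error at $Q_k$ exceeds $\Psi(Q_k)^{1-c/2}$ only on a set of measure $O(k^{-2})$. The Borel--Cantelli lemma and monotonicity in $Q$ prove Theorem~\ref{th1}. \qed

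\section{The overlap estimate}\label{s3}

To parameters $Q,J>0$ and $M\ge2$ we always attach
\[
P=\frac{\sqrt{QJ}}M,\qquad X=MJ,\qquad t=\frac{Q}{M^2J}.
\]
For $h,k,\tilde h,\tilde k\in\Z^n$, $m\in\Z^2$ and $\rho\in\R$, write
\[
\eta=h-\rho k,\qquad\tilde\eta=\tilde h-\rho\tilde k,\qquad f(\rho)=H(\eta)-H(\tilde\eta)-m_1+\rho m_2 .
\]
Let $\nu_\rho(Q,J,M)$ be the number of tuples $(h,k,\tilde h,\tilde k,m)$ with
\begin{equation}\label{nu}
|k|,|\tilde k|\le M,\qquad|\eta|,|\tilde\eta|\sim J,\qquad|f(\rho)|\le1/Q,\qquad|f'(\rho)|\le1/P .
\end{equation}
It is $1$-periodic in $\rho$ and non-increasing in $Q$. For $J\ge3$ put $\nu'_\rho=\nu_\rho$. For $J<3$ let $\nu'_\rho$ count only the tuples with $h\wedge k\ne0$ and $\tilde h\wedge\tilde k\ne0$. Since $h\wedge k=\eta\wedge k$, we have $\nu'_\rho=0$ unless $X\ge1/2$. In the critical case $t=1$ we omit $Q$ and write $\nu_\rho(J,M)$.

These counts are energies. For a positive measure $\mathfrak m$ on $(\R/\Z)^2$ and a symmetric parallelogram $\mathcal D$,
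\begin{equation}\label{energy}
\iint\#\{m\in\Z^2:\theta-\tilde\theta-m\in\mathcal D\}\,d\mathfrak m(\theta)\,d\mathfrak m(\tilde\theta)\asymp|\mathcal D|^{-1}\|\mathfrak m*1_{\mathcal D}\|_2^2,
\end{equation}
where $1_{\mathcal D}$ is periodized. To see this, expand the square and cover $2\mathcal D$ by four translates of $\mathcal D$. So the square root of the energy obeys the triangle inequality up to an absolute constant. Also, a bounded dilation of $\mathcal D$ changes the energy by a bounded factor. The same holds on $\R/\Z$. We get $\nu_\rho$ by placing unit masses at the points $(h\cdot x_\eta,k\cdot x_\eta)$ and taking $\mathcal D=\{|\theta_1-\rho\theta_2|\le1/Q,\ |\theta_2|\le1/P\}$.

\begin{lemma}[Overlap estimate]\label{over}
Let $QJ\ge1$, and let $I$ be an interval with $|I|\ge P/Q$. Let $\chi$ be smooth and supported in $\{1.1\le|\eta|\le1.9\}$, and let $|c_{h,k}|\le1$. Then
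\[
\sum_{\substack{q\sim Q\\ r/q\in I}}\bigg|\sum_{h,\ |k|\le M}c_{h,k}\,\chi\Big(\frac{qh-rk}{qJ}\Big)\hat\sigma(qh-rk)\bigg|^2\ll Q^2(QJ)^{1-n}\int_{3I}\nu_\rho(Q,J,M)\,d\rho .
\]
The implied constant depends only on finitely many derivatives of $\chi$. If $c_{h,k}=0$ whenever $h\wedge k=0$, then $\nu$ may be replaced by $\nu'$.
\end{lemma}

\begin{proof}
Fix $\rho$, and consider the pairs with $|r/q-\rho|\le P/(20Q)$. Put $p=r-\rho q$, so that $\xi=qh-rk=q\eta-pk$. Only $|\eta|\sim J$ contributes. By symmetry it suffices to treat the first term of \eqref{sp}.

We have $H(\xi)-\xi\cdot x_\eta\ll p^2M^2/(QJ)\ll1$, and the derivatives of this difference with respect to $q/Q$ and $p/P$ are bounded too. So each summand is $(QJ)^{(1-n)/2}e(\xi\cdot x_\eta)$ times a uniformly smooth function of $(q/Q,p/P)$. We remove the latter by expanding it in a Fourier series.

Now insert a majorant $\omega(q/Q)\omega(p/P)$ with $\hat\omega$ compactly supported, expand the square, and apply Poisson summation in $(q,r)$. The sum over our pairs is $\ll(QJ)^{1-n}QP\,\nu_\rho$. Integrating over $\rho\in3I$ counts each pair with weight $\gg P/Q$.
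\end{proof}

We apply the lemma after a smooth partition of unity in which $J$ runs over powers of $\sqrt2$.

\section{Second moment bounds}\label{s4}

In the four propositions below, $n=3$ and $R$ is large. Let
\[
\delta(\rho,M)=\min_{(d,b)\in\Z^2\setminus0}\max\big(|d|/M,\ M|d\rho-b|\big).
\]
By Minkowski's theorem $1/M\le\delta(\rho,M)\le1$.

\begin{prop}\label{pA}
Let $X\ge1/2$ and $0<\delta\le1$, and let $E=\{\rho\in[0,1]:\delta(\rho,M)\sim\delta\}$. Then
\begin{align}
\int_E\nu'_\rho(J,M)\,d\rho&\ll(MX)^\eps X^4(1+J/M)\,\delta^{1/36}\big(1+\delta^{-1}X^{-1/2}\big),\label{A1}\\
\int_E\nu_\rho(J,M)\,d\rho&\ll(MX)^\eps X^4(1+J/M)\,\delta^{-C}.\label{A2}
\end{align}
\end{prop}

Summing \eqref{A1} over dyadic $\delta$ gives
\begin{equation}\label{A3}
J^{-2}\int_0^1\nu'_\rho(J,M)\,d\rho\ll(MX)^\eps M^3\big(J^3+(JM)^{3/2}\big).
\end{equation}

\begin{prop}\label{pB}
There are absolute constants $\gamma,c_0\in(0,1/100)$ with the following property. Suppose that $R^{1/20}\le J,M\le R$, that $M\le R^\gamma J$, and that $R^{-\gamma}M^2J\le Q_0\le Q\le R^2$. Then for $|I|\ge R^{-\gamma}J/M$,
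\[
\int_I\nu_\rho(Q,J,M)\,d\rho\ll\Big(\frac{Q_0}Q\Big)^{c_0}\sum_{J'\in\{J/2,J,2J\}}\int_{3I}\nu_\rho(Q_0,J',M)\,d\rho+\frac{|I|M^3J^5}{R^{1/100}}.
\]
\end{prop}

\begin{prop}\label{pC}
There is an absolute $\tau\in(0,\gamma/10)$ such that, for $R^{1/4-\tau}\le J,M\le R^{1/4+\tau}$ and $|I|\ge R^{-\tau}$,
\[
\int_I\nu_\rho(J,M)\,d\rho\ll|I|X^4 .
\]
\end{prop}

These three results combine as follows. Suppose that, for a sufficiently small $\tau_1>0$,
\begin{equation}\label{range}
J/R^{1/4},\quad M/R^{1/4},\quad Q/R^{3/4},\quad|I|\quad\text{all lie in }[R^{-\tau_1},R^{\tau_1}].
\end{equation}
If $t\ge1$, then, with $J'$ running over powers of $\sqrt2$,
\begin{equation}\label{comb}
\sum_{J'\ll J}\frac1{J'}\Big(\int_{3I}\nu'_\rho(Q,J',M)\,d\rho\Big)^{1/2}\ll|I|^{1/2}M^2J\,t^{-c}.
\end{equation}
For $J'\ge R^{1/4-\tau/2}$, use Proposition~\ref{pB} with $Q_0=\min(Q,M^2J')$ and then Proposition~\ref{pC}. The main terms form a geometric series, and the error terms save a power of $R$. For smaller $J'$, \eqref{A3} gives a total of $O(|I|^{1/2}M^2JR^{C\tau_1-3\tau/8})$.

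The last proposition also covers $t<1$. Let $N_{J,M}(q,r)$ count the pairs $a,a'\in\Z^3$ with
\[
\dist(a,q\Sigma)\le1/J,\qquad0<|a'-(r/q)a|\le1/M .
\]

\begin{prop}\label{pD}
Suppose that \eqref{range} holds with a sufficiently small absolute $\tau_1>0$. Then
\begin{align}
\sum_{q\sim Q,\ r/q\in I}N_{J,M}(q,r)^2&\ll|I|Q^4M^{-2}(1+t^2),\label{D1}\\
\sum_{q\sim Q,\ 0\le r<q}N_{M,M}(q,r)^2&\ll Q^4M^{-2}\big((Q/M^3)^{1/2}+(Q/M^3)^2\big).\label{D2}
\end{align}
\end{prop}

\begin{proof}[Proof of Theorem \ref{th2}]
Choose $\tau_2$ sufficiently small in terms of $\tau_1$, and then $\tau_3$ sufficiently small in terms of $\tau_2$ and $n$. We may assume that all $q\in\mathcal Q$ are large. A \emph{block} consists of the $q\in\mathcal Q$ with $q\sim Q_i$ and $M_q=M_i$, where $Q_i,M_i$ are powers of two. Put $R_i=Q_iM_i$, and let $V_i$ be $M_i^{-n}$ times the size of the block.

If the constant $c$ of the theorem is small, then $\log M_i/\log R_i\le1/(n+1)+\tau_3$. Sort the blocks into $O(1)$ classes by placing this ratio in intervals of length $\tau_3$, with $1/(n+1)$ among the endpoints. It suffices to treat one class. For two of its blocks, labelled so that $R:=R_1\ge R_2$, we have
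\begin{equation}\label{class}
M_2\le R^{\tau_3}M_1,\qquad Q_2\le R^{\tau_3}Q_1 .
\end{equation}
Their contribution to the variance is
\begin{equation}\label{cov}
(M_1M_2)^{-n}\sum_{q,r}\ \sum_{h,k\ne0}\hat\phi(h/M_1)\overline{\hat\phi(k/M_2)}\,\hat\sigma(qh-rk).
\end{equation}
We need only an upper bound. Since $V_i\le\min(V,R_i)$, contributions $O(R^{-c}(V_1V_2+\sqrt{V_1V_2}))$ sum to $O(V^{2-c/2})$. We call these negligible.

\emph{Parallel frequencies.} If $h\wedge k=0$, write $(h,k)=(bk_0,dk_0)$ with $b,d$ coprime and $d\ge1$. Then $|k_0|^2\le M_1M_2/|bd|$. The terms with $qb=rd$, over all blocks, contribute at most a constant times
\begin{equation}\label{gcd}
\sum_{q,r\in\mathcal Q}(M_qM_r)^{-n/2}\Big(\frac{\gcd(q,r)^2}{qr}\Big)^{n/2}\le V\sum_{b,d\ge1}(bd)^{-n/2}\ll V .
\end{equation}
For the other terms use $\hat\sigma(\xi)\ll1/|\xi|$. By Schur's test, the matrix with entries $|qb-rd|^{-1}$ (and zero if $qb=rd$) on $\mathcal S\times\mathcal S'$ has norm $O(\log(2|\mathcal S||\mathcal S'|))$. Apply this to the sets $\{M_q=M_1\}$ and $\{M_r=M_2\}$. In absolute value these terms total
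\[
\ll V\log V\sum_{M_1,M_2}(M_1M_2)^{-1/2}\log^3(M_1M_2)\ll V\log V .
\]

\emph{The other frequencies.} Let $W(q,r)$ be the inner sum in \eqref{cov}, restricted to $h\wedge k\ne0$. There are $O((M_2J)^n)$ such pairs with $|qh-rk|\le qJ$. Indeed, if one exists, the planar region containing the points $(h_i,k_i)$ has two independent lattice points, and hence $O(M_2J)$ in all. So
\begin{equation}\label{triv}
W(q,r)\ll(M_1M_2)^nR^{-(n-1)/2}.
\end{equation}
This settles $n\ge5$.

By Cauchy--Schwarz, $W$ contributes at most $\sqrt{\mathcal HV_1V_2}$, where
\[
\mathcal H=(M_1M_2)^{-n}\sum_{q\sim Q_1,\ r\sim Q_2}|W(q,r)|^2.
\]
We apply Lemma~\ref{over} with $Q=Q_1$, $M=M_2$ and $1/M\ll J\ll M_1$. By \eqref{class} and periodicity,
\begin{equation}\label{HS}
\mathcal H\ll R^{C\tau_3}(M_1M_2)^{-n}\max_JQ^2(QJ)^{1-n}\int_0^1\nu'_\rho(Q,J,M)\,d\rho .
\end{equation}

\emph{The case $n=4$.} Here $Q\ge M^2J$. Choose coprime $b,d$ with $1\le d\le2M$ and $|d\rho-b|\le1/(2M)$. For a tuple counted by $\nu'_\rho$, the vectors $\zeta=dh-bk$ and $\tilde\zeta=d\tilde h-b\tilde k$ are non-zero. They lie within $1/2$ of $d\eta$ and $d\tilde\eta$, so they have size $\asymp Z=dJ$. By Taylor's formula,
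\[
\|H(\zeta)-H(\tilde\zeta)\|\ll|df(\rho)-(d\rho-b)f'(\rho)|+1/Z\ll1/Z .
\]
The sum \eqref{wave} is $O(Z^{5/2}q^{3/2})$. So a Fej\'er kernel of length $G\asymp Z^{3/4}$ bounds the number of such pairs $\zeta,\tilde\zeta$ by $O(Z^8/G+Z^5G^3)=O(Z^{29/4})$. Each pair comes from $O((M/d)^8)$ tuples. The $\rho\in[0,1]$ with $d\sim D$ have measure $O(D/M)$. Hence $\int_0^1\nu'_\rho\,d\rho\ll X^{29/4}$, and \eqref{HS} gives $\mathcal H\ll R^{C\tau_3-1/10}$.

\emph{The case $n=3$.} By \eqref{triv} we may assume $M_1,M_2\ge R^{1/15}$. Put
\[
L_i=\frac{R_i}{M_i^4},\qquad\beta=\frac{R_2}{R_1},\qquad t=\frac{Q_1}{M_2^2M_1}=\Big(\frac{L_1L_2}\beta\Big)^{1/2}.
\]
Suppose first that $t\ge R^{\tau_2}$. In \eqref{HS} use \eqref{A3} for $J\le M_1R^{-\gamma/2}$. For larger $J$ use Proposition~\ref{pB} on a long interval, followed by \eqref{A3}. Then $\mathcal H\ll R^{C\tau_3}(R^{-3\gamma/4}+t^{-c_0}+R^{-1/100})$, which is negligible.

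Now let $t<R^{\tau_2}$. Since $L_i\ge R^{-4\tau_3}$, we have $M_i=R^{1/4+O(\tau_2)}$ and $Q_i=R^{3/4+O(\tau_2)}$. So \eqref{range} holds with room to spare for $J=M_1$ and $I=[Q_2/2Q_1,2Q_2/Q_1]$. We shall bound \eqref{cov}, apart from terms already dealt with, by a constant times
\begin{equation}\label{goal}
\big(\beta\min(L_1L_2,1/(L_1L_2))\big)^c\sqrt{V_1V_2}.
\end{equation}
A block is determined by the powers of two $R_i$ and $L_i$, and all the $L_i$ in our class lie on the same side of $1$. So \eqref{goal} sums to $O(V)$ by Schur's test.

If $t\ge1$, then Lemma~\ref{over} and \eqref{comb} give $\mathcal H\ll|I|(M_2/M_1)t^{-c}\ll\beta t^{-c}$. This implies \eqref{goal}, because $\beta\le L_1L_2\le t^2$.

Finally let $t<1$, so that $L_1,L_2\le1$. By \eqref{sp}, $\int F_q\,d\sigma=M_1^{-3}(\hat\phi(0)+O(R^{-c}))$, and similarly for $F_r$. Up to a negligible error, the whole of \eqref{cov} is therefore at most $\sum_{q,r}\int F_qF_r\,d\sigma$. By the decay of $\phi$,
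\[
\int F_qF_r\,d\sigma\ll R^{-2}+\sum_{K=2^j\le R^{\tau_2}}K^{-C}R^{-2}\,\mathcal N_K(q,r).
\]
Here $C$ is as large as we like, and $\mathcal N_K$ counts the $a,a'$ with $\dist(a/q,\Sigma)\ll K/R_1$ and $|a/q-a'/r|\ll K/R_2$. All bounds below are polynomial in $K$, so we suppress $K$.

Let $g=\gcd(q,r)$. By \eqref{landau} there are $O(g^3/R+g^{3/2})$ pairs with $a/q=a'/r$. The first term is covered by \eqref{gcd}. The matrix $(g^{3/2})$ has norm $O((Q_1Q_2)^{3/4+\eps})$ by Schur's test. So the second term contributes $O(R^{C\tau_2-1/8}\sqrt{V_1V_2})$.

For the pairs with $a/q\ne a'/r$, Cauchy--Schwarz and \eqref{D1} give $O(\sqrt{\beta V_1V_2})$. There is also a second bound. Both fractions are within $O(1/R_2)$ of $\Sigma$, so their roles are symmetric. Let $Q'\le Q''$ be $Q_1,Q_2$ in increasing order. Apply \eqref{D2} with $Q=Q'$ and $M\asymp R_2/Q''$ to each of the $O(Q''/Q')$ periods of the larger denominator. This gives
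\[
O\Big(\sqrt{\beta(s^{1/2}+s^2)V_1V_2}\Big),\qquad s=Q'Q''^3/R_2^3\le\beta^{-3}(L_1L_2)^{1/4}.
\]
The smaller of the two bounds is $O(\sqrt{\beta s^{1/6}V_1V_2})$, which proves \eqref{goal}.
\end{proof}

\section{Lattices in dimension seven}\label{s5}

From now on $n=3$. This section proves Proposition~\ref{pA}. Let $\mathcal P(Z,\Delta)$ count the pairs of non-zero $\zeta,\tilde\zeta\in\Z^3$ of length at most $Z$ with $\|H(\zeta)-H(\tilde\zeta)\|\le\Delta$.

\begin{lemma}\label{first}
For $Z,G\ge1$ and $0<\Delta\le1$,
\[
\mathcal P(Z,\Delta)\ll\Delta Z^6+Z^{14/3+\eps},\qquad\sum_{q\sim G}N(q,\Delta)^2\ll\Delta^2G^5+G^{7/2+\eps}.
\]
\end{lemma}

\begin{proof}
We bootstrap as in \cite{Hu1}. Suppose the first bound holds with last term $Z^{4+a}$, where $2/3\le a\le2$. This is trivial for $a=2$. Split the Fourier sum in \eqref{landau} dyadically. By \eqref{sp} and the argument of Lemma~\ref{over} in one variable, the part with $|\zeta|\sim Z$ has square sum $\ll G^{-1}Z^{-2}\mathcal P(2Z,1/G)$ over $q\sim G$. Hence
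\[
\sum_{q\sim G}N(q,\Delta)^2\ll\Delta^2G^5+G^2\Delta^{-2}+G^3\Delta^{-a}.
\]
Use this for $\Delta\ge G^{-2/(2+a)}$, and monotonicity for smaller $\Delta$. This gives the second bound with last term $G^{3+b}$, where $b=2a/(2+a)\ge1/2$.

In turn, a Fej\'er kernel and \eqref{wave} give $\mathcal P(Z,1/G)\ll Z^6/G+Z^2G^2+Z^4G^b$. Use this for $G\le Z^{2/(1+b)}$, and monotonicity beyond. This gives the first bound with $a$ replaced by $a'=2b/(1+b)$. Since $1/a'=1/(2a)+3/4$, iteration drives $a$ to $2/3$ and $b$ to $1/2$.
\end{proof}

Let $\mathcal K\subset\R^N$ be a symmetric convex body with successive minima $\lambda_i$ and polar body $\mathcal K^*$. Minkowski's second theorem and Mahler's duality theorem \cite[Ch.~VIII]{Ca} give the standard estimates
\begin{equation}\label{mahler}
\#(\mathcal K\cap\Z^N)\asymp\prod_i\max(1,1/\lambda_i)\asymp\operatorname{vol}(\mathcal K)\,\#(\mathcal K^*\cap\Z^N).
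\end{equation}

For $z=(x,y,s)\in\Sigma^2\times[1/4,4]$ define vectors in $\R^7$ by
\[
\mathbf e(z)=(\n_x,\ s\n_y,\ \n_x\cdot x-s\,\n_y\cdot y),\qquad\mathbf f(z)=(x,-y,-1).
\]
They satisfy
\begin{equation}\label{ef}
\mathbf f(z')\cdot\mathbf e(z)=\n_x\cdot(x'-x)-s\,\n_y\cdot(y'-y)\ll|z-z'|^2 ,
\end{equation}
and in particular $\mathbf e(z)\perp\mathbf f(z)$. For $T\ge1$ let $\mathcal K_T(z)$ be the ellipsoid with semi-axis $T$ along $\mathbf e$, semi-axis $1/T$ along $\mathbf f$, and five other semi-axes equal to $1$. Its polar is obtained by exchanging $\mathbf e$ and $\mathbf f$. By \eqref{ef}, the norms defined by $\mathcal K_T(z)$ and $\mathcal K_T(z')$ are comparable if $|z-z'|\ll1/T$.

Let $A_\delta$ and $A^*_\delta$ count the integer points in $\delta\mathcal K_T(z)$ and $\delta\mathcal K_T(z)^*$. Let $\E$ denote the average over $z$. For a rational subspace $W$, let $\cov_{T,z}(W)$ be the covolume of $W\cap\Z^7$ in the norm defined by $\mathcal K_T(z)$. Then $A_1\asymp A_1^*\asymp\max_W1/\cov_{T,z}(W)\le T$.

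\begin{lemma}\label{marg}
We have $\E A_1^2\ll T^\eps$.
\end{lemma}

\begin{proof}
Let $T\ge L$ with $L$ large, and let $B$ be a ball of radius $1/T$ in the parameter space. We claim that for each $W$ and $1\le K\le L$, the set
\[
E_K=\{z\in B:\cov_{TL,z}(W)\le K^{-1}\cov_{T,z}(W)\}
\]
has measure $O(K^{-2}|B|)$.

Let $z\in E_K$. Work in the norm of $\mathcal K_T(z)$, using its semi-axes as an orthonormal basis. On passing from $T$ to $TL$, the only Pl\"ucker coordinates that decrease are those which involve the $\mathbf e$-axis and not the $\mathbf f$-axis. So all other coordinates of $W$ have relative size at most $1/K$. It follows that $W$ contains a vector within $O(1/K)$ of $T\mathbf e(z)$. It also follows that $\mathbf f(z)\cdot\mathbf w\ll1/(KT)$ for every unit vector $\mathbf w\in W$.

Use the first fact at $z$ and the second at $z'$. This gives $\mathbf f(z')\cdot\mathbf e(z)\ll1/(KT^2)$ for all $z,z'\in E_K$. In local coordinates $\xi\in\R^4$ on $\Sigma^2$, \eqref{ef} equals $\mathfrak q(\xi-\xi')+O(T^{-3})$. Here $\mathfrak q$ is a quadratic form that depends only on $B$, with $|\det\mathfrak q|\asymp1$. By polarization, the $\mathfrak q$-Gram matrix of the edges of any simplex with vertices in the projection of $E_K$ has entries $O(1/(KT^2))$. So all these simplices have volume $O(K^{-2}T^{-4})$, and hence so does the convex hull of the projection. This proves the claim.

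Following \cite{EMM}, put $\Phi_T(z)=\max_W\theta^{j(7-j)}/\cov_{T,z}(W)$, where $j=\dim W$ and $\theta=cL^{-2}$. Since
\[
\cov(W\cap W')\cov(W+W')\le\cov(W)\cov(W'),
\]
at most one $W$ of each dimension has a term exceeding $\theta\Phi_T$ at the centre of $B$. Covolumes change by factors $O(L)$, so for small $c$ only these subspaces can attain $\Phi_{TL}$ on $B$. There are at most eight of them. The claim now gives $\E\Phi_{TL}^2\le C(\log L)\,\E\Phi_T^2$, with $C$ independent of $L$. Iterate this, with $L$ large in terms of $\eps$.
\end{proof}

\begin{lemma}\label{mixed}
For $0<\delta\ll1$ we have $\E\big[(A_\delta-1)A^*_\delta\big]\ll T^\eps\delta^{5+1/36}(1+\delta^{-1}T^{-1/2})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{marg} we may assume that $\delta$ is small. We suppress factors $T^\eps$ and put $w=\delta^2T$. We first show that the first minima of $\mathcal K_T(z)$ and of its polar satisfy
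\begin{equation}\label{tails}
|\{\lambda_1\le\delta\}|\ll\delta^7+\delta^{14/3}T^{-1/3},\qquad|\{\lambda_1^*\le\delta\}|\ll\delta^7+\delta^{7/2}T^{-1/2}.
\end{equation}

A non-zero integer point $(\zeta,\tilde\zeta,m)$ of $\delta\mathcal K_T(z)$ has $|\zeta|\asymp|\tilde\zeta|\asymp Z$ for some dyadic $1\le Z\ll\delta T$. After a change of sign, $x$ and $y$ are within $O(\delta/Z)$ of $x_\zeta$ and $x_{\tilde\zeta}$. Hence $H(\zeta)-H(\tilde\zeta)-m\ll\delta^2/Z$. The point confines $(y,s)$ to a set of measure $O((\delta/Z)^3)$. By \eqref{band} it then confines $x$ to a set of measure $O(\delta/(TZ))$. Summing with Lemma~\ref{first} gives the first bound.

A non-zero integer point $(a,-\tilde a,-q)$ of $\delta\mathcal K_T(z)^*$ has, up to sign, $q\sim G$ with $1\le G\ll\delta T$. It satisfies
\[
|a-qx|,\ |\tilde a-qy|\ll\delta,\qquad\n_x\cdot(a-qx)-s\,\n_y\cdot(\tilde a-qy)\ll\delta/T.
\]
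Let $\delta/T+|\n_y\cdot(\tilde a-qy)|\sim\Delta$, so that $\Delta\ll\delta$. Then $a$ and $\tilde a$ lie within $O(\Delta+\delta^2/G)$ of $q\Sigma$. For given $x,y$, the measure of $s$ is $O(\delta/(T\Delta))$. By \eqref{band} and Lemma~\ref{first}, the total measure is
\[
\ll\frac\delta{T\Delta}\min\Big(\frac{\delta^2}{G^2},\frac\Delta G\Big)^2\Big(\Big(\Delta+\frac{\delta^2}G\Big)^2G^5+G^{7/2}\Big)\ll\frac{\delta^6G+\delta^3G^{1/2}}T .
\]
This gives the second bound in \eqref{tails}.

Let $U=\delta/\lambda_1$ if this is at least $1$, and $U=0$ otherwise. Define $U_*$ in the same way from $\lambda_1^*$. Consider how many successive minima are at most $\delta$. By \eqref{mahler},
\[
D:=A_\delta-1\ll\delta^3A_1+U^2,\qquad A^*_\delta\ll1+\delta^3A_1+D_*,\quad D_*:=U_*+\min(U_*^2,w).
\]
By \eqref{tails} and Lemma~\ref{marg}, $\E D^2\ll\delta^6+\delta^{16/3}w^{-1/3}$. As $D$ is an integer, this also bounds $\E D$ and $\E D^{3/2}$. It disposes of $\E[D(1+\delta^3A_1)]$, by Cauchy--Schwarz. Also $\E U_*^{7/2}\ll\delta^7+\delta^{9/2}w^{-1/2}$, by \eqref{tails}.

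Suppose $w\ge1/\delta$. Then $\E D^2\ll\delta^{17/3}$, and \eqref{tails} gives $\E D_*^2\ll\delta^7+\delta^{9/2}w^{-1/4}\ll\delta^{19/4}$. So $\E[DD_*]\ll\delta^{125/24}$.

Suppose $w\le1/\delta$. We use $D_*\ll U_*^{7/6}\max(1,w)^{5/12}$ and H\"older's inequality with exponents $3/2$ and $3$. This gives
\[
\E[DD_*]\ll\delta^{5+1/18}w^{-7/18}\max(1,w)^{5/12}\ll\delta^{5+1/36}(1+w^{-1/2}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pA}]
Put $T=2X$. To a tuple counted by $\nu_\rho(J,M)$ attach $\mathbf h=(h,\tilde h,m_1)$, $\mathbf k=(k,\tilde k,m_2)$ and $z=(x_\eta,x_{\tilde\eta},|\tilde\eta|/|\eta|)$. Then
\[
\mathbf h-\rho\mathbf k=|\eta|\mathbf e(z)-(0,0,f(\rho)),\qquad\mathbf f(z)\cdot\mathbf k=-f'(\rho).
\]
So $\mathbf h-\rho\mathbf k\in CM^{-1}\mathcal K_T(z)$ and $\mathbf k\in CM\mathcal K_T(z)$.

Let $(d,b)$ attain $\delta(\rho,M)$. Then $d\ne0$. There are $\gg\delta^{-2}$ ways to complete it to a basis of $\Z^2$ by a vector $(d',b')$ with $|d'|/M,\ M|d'\rho-b'|\ll1/\delta$. For each of them,
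\[
\mathbf w=d\mathbf h-b\mathbf k\in C\delta\,\mathcal K_T(z),\qquad\mathbf w'=d'\mathbf h-b'\mathbf k\in C\delta^{-1}\mathcal K_T(z).
\]
Let $\zeta,\zeta'\in\Z^3$ be the first components of $\mathbf w,\mathbf w'$. For tuples counted by $\nu'$ we have $\zeta\ne0$, because either $h\wedge k\ne0$ or $J\ge3$. Since $|\zeta-d\eta|\le1$, it follows that $|\zeta|\gg|d|J$.

The two inclusions persist on a set of $z$ of measure $\gg T^{-5}$. By \eqref{mahler}, the number of pairs $(\mathbf w,\mathbf w')$ that occur is therefore
\[
\ll T^5\,\E[(A_{C\delta}-1)A_{C/\delta}]\ll T^5\delta^{-7}\,\E[(A_{C\delta}-1)A^*_{C\delta}].
\]
Fix such a pair. The primitive vector $(d,d')$ satisfies $|d|\ll|\zeta|/J$ and $|d\zeta'-d'\zeta|=|k|\le M$. This symmetric convex region has area $O(M/J)$, so there are $O(1+M/J)$ choices. Then $(b,b')$ is determined up to sign and up to multiples of $(d,d')$, and adding such a multiple shifts $\rho$ by an integer. The basis and the pair determine the tuple.

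As the determinant is $\pm1$, either $|d|\gg\delta M$ or $|d'|\gg M/\delta$. So the basis confines $\rho$ to an interval of length $O(M^{-2})$. Altogether
\[
\int_E\nu'_\rho\,d\rho\ll\delta^2\,\frac{1+M/J}{M^2}\,T^5\delta^{-7}\,\E[(A_{C\delta}-1)A^*_{C\delta}],
\]
and Lemma~\ref{mixed} gives \eqref{A1}.

For \eqref{A2}, order the basis so that $|d|\gg\delta M$. Both $\mathbf w$ and $\mathbf w'$ lie in $C\delta^{-1}\mathcal K_T(z)$. If $X\ll\delta^{-2}$, this leaves only $\delta^{-C}$ tuples. Otherwise $|\zeta|\ge|d|J-C/\delta\gg|d|J$. The same count then applies with a loss of $\delta^{-C}$, and Lemma~\ref{marg} finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{pB}}\label{s6}

We may assume $Q\ge2Q_0$. Put $\lambda=R^{-\gamma}J/M$ and $P_0=\sqrt{Q_0J}/M$. Suppose a tuple satisfies \eqref{nu} at $\rho$. Within distance $5\lambda$ of $\rho$ we have $f^{(j)}\ll J(M/J)^j$ for $j\ge2$. So there $f$, $f'$ and $f''$ agree to within $R^{-10}$ with a polynomial of degree $D=D(\gamma)$ and its derivatives.

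We use the inequalities of Markov and Remez \cite[Ch.~5]{BE} in the following form. Suppose a polynomial of degree at most $D$ has supremum norm $1$ on an interval $E$. Then its $j$th derivative is $O_D(|E|^{-j})$ on $E$. Moreover, the subset of $5E$ on which its modulus is at most $\theta$ has measure $O_D(\theta^{1/D}|E|)$.

Call the tuple \emph{flat} at $\rho$ if $|f|\le1/Q_0$ on $[\rho-\lambda,\rho+\lambda]$. If it is not flat, let $E$ be the largest interval centred at $\rho$ on which $|f|\le1/Q_0$. Taylor's formula gives $|E|\gg P_0/Q_0$. So $f'\ll1/P_0$ on $E$, by Markov's inequality. Thus throughout $E$ the tuple satisfies \eqref{nu} with $Q_0$ in place of $Q$, up to constants and with $J/2\le|\eta|,|\tilde\eta|<4J$. By the Remez inequality, $|f|\le1/Q$ holds only on a subset of $5E$ of measure $O((Q_0/Q)^{1/D}|E|)$. Apply Vitali's covering lemma for each tuple, sum over tuples, and use \eqref{energy}. This gives the first term in the proposition, with $c_0=1/D$.

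It remains to show that $O(R^{-1/100}M^3J^5)$ tuples are flat at any given $\rho$. Put $d=\lceil2/\lambda\rceil\ll R^{2\gamma}$, and choose $b$ with $|b/d-\rho|\le\lambda/2$. Let $\zeta=dh-bk$ and $\tilde\zeta=d\tilde h-b\tilde k$. Both have size $\asymp Z=dJ$. The vectors $\zeta,\tilde\zeta,k,\tilde k$ determine the tuple up to $O(1)$ choices.

Write $Z\,k^TH''(\zeta)k=|\pi_\zeta k|^2$, where $\pi_\zeta:\R^3\to\R^2$ is linear, with kernel $\R\zeta$ and singular values $\asymp1$. At $b/d$ we have $|f|\le1/Q_0$ and $f''\ll1/(Q_0\lambda^2)$. Hence
\begin{equation}\label{flat}
\|H(\zeta)-H(\tilde\zeta)\|\ll\frac{R^{3\gamma}}{M^2J},\qquad|\pi_\zeta k|^2-|\pi_{\tilde\zeta}\tilde k|^2\ll\frac{R^{3\gamma}}{J^2}.
\end{equation}
Let $g=g(\zeta)$ be the greatest common divisor of the coordinates of $\zeta$. Put $\pi=\pi_\zeta$, $\mathcal V=R^\gamma gM^3$ and $\Delta=c/(ZM)$, with $c$ small. We claim that
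\begin{equation}\label{orth}
\#\{u,v\in\Z^3:\ |u|,|v|\le2M,\ |\pi u\cdot\pi v|\le\Delta\}\ll\mathcal V\log R .
\end{equation}

The lattice $\pi\Z^3$ has covolume $\asymp g/Z$, and its non-zero vectors have length $\gg1/Z$. There are $O(1+Mg/Z)$ vectors $u$ with $\pi u=0$, and they contribute $O(\mathcal V)$. There are $O(M)$ vectors $u$ with $0<|\pi u|\le1$. Each confines $v$ to a slab of width $O(1)$, so they contribute $O(M^3)$. The same holds with $u$ and $v$ exchanged.

Now let $|\pi u|,|\pi v|>1$. As $\pi u$ varies on a line $l$ through $0$, the point $\pi v$ stays in a symmetric rectangle of area $O(M\Delta)$. For small $c$ it therefore stays on one line $l'\ne l$. So the lines that occur are matched in pairs. Let $n(l)$ count the $|u|\le2M$ with $\pi u\in l\setminus0$. The sum $u+v$ determines $\pi u$ and $\pi v$, so $n(l)n(l')\ll\mathcal V$.

Suppose $n(l)\ge s$. If the vectors $u$ counted by $n(l)$ are collinear, their primitive direction has length $O(M/s)$. Otherwise they span a plane whose primitive normal lies in $\zeta^\perp$ and has length $O(M^2/s)$. So the number of such lines is $O(M^3/s^3+1+M^4g/(Zs^2))=O(1+\mathcal V/s^2)$. The matched pairs with $\max(n(l),n(l'))\sim s$ thus contribute $O((1+\mathcal V/s^2)\min(s^2,\mathcal V))=O(\mathcal V)$. This proves \eqref{orth}.

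Taking $u=k-k'$ and $v=k+k'$, we see that \eqref{orth} bounds the number of $k,k'$ with $\big||\pi k|^2-|\pi k'|^2\big|\le\Delta$. By Cauchy--Schwarz, for given $\zeta,\tilde\zeta$ the second condition in \eqref{flat} has $O(R^{C\gamma}M^3\sqrt{g(\zeta)g(\tilde\zeta)})$ solutions.

Now consider the first condition. By Lemma~\ref{first} and \eqref{energy}, the number of its solutions with $\zeta$ and $\tilde\zeta$ both divisible by $g$ is $O(g^{-11/3}R^{C\gamma}(J^5M^{-2}+J^{14/3}))$. Indeed, after division by $g$ the difference must lie near one of $g$ points modulo $1$. We insert the weights $\sqrt g$ by the triangle inequality for energies, since $\sum g^{1/2-11/6}<\infty$. The number of flat tuples is then
\[
\ll R^{C\gamma}M^3J^5(M^{-2}+J^{-1/3})\ll R^{C\gamma-1/60}M^3J^5,
\]
with $C$ absolute. It remains to choose $\gamma$ small. \qed

\section{Removing the loss}\label{s7}

We prove Proposition~\ref{pC} by passing to the dual counting problem and back. The round trip makes $J$ smaller and costs a constant factor. Proposition~\ref{pB} more than repays that cost.

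Let $QJ\ge1$ and $\ell=(QJ)^{-1/2}$. Fix $\rho$ and $x,y\in\Sigma$. For $(q,r,a,a',\tilde a,\tilde a')\in\R^{14}$ put
\[
p=r-\rho q,\qquad v=a-qx,\qquad u=a'-\rho a-px .
\]
Let $v_{\rm n}$ and $v_{\rm t}$ be the components of $v$ normal and tangent to $\Sigma$ at $x$. The \emph{box} $(Q,J,M)$ is defined by
\[
|q|\le Q,\qquad|p|\le P,\qquad|v_{\rm t}|\le Q\ell,\qquad|v_{\rm n}|\le1/J,\qquad|u|\le1/M,
\]
together with the same conditions on $\tilde a,\tilde a'$ relative to $y$. Its volume is $\asymp t^{7/2}$. Let $B_\rho(Q,J,M)$ be its number of integer points, averaged over $x$ and $y$.

Use the pairing $h\cdot a-k\cdot a'-\tilde h\cdot\tilde a+\tilde k\cdot\tilde a'-m_1q+m_2r$. The polar body is then comparable to the one given by
\begin{equation}\label{polar}
\begin{gathered}
|k|\le M,\qquad|\eta_{\rm n}|\le J,\qquad|\eta_{\rm t}|\le J\ell,\qquad\text{the same for }\tilde k,\tilde\eta\text{ at }y,\\
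|\eta\cdot x-\tilde\eta\cdot y-m_1+\rho m_2|\le1/Q,\qquad|k\cdot x-\tilde k\cdot y-m_2|\le1/P .
\end{gathered}
\end{equation}
By \eqref{mahler}, its average number of integer points is $\asymp t^{-7/2}B_\rho$. Bounded dilations change these counts by bounded factors, and we ignore them.

\begin{lemma}\label{dual}
We have $\nu_\rho(Q,J,M)\ll X^4t^{-3/2}B_\rho(Q,J,M)$. Conversely, for large $J$ and $M$,
\begin{equation}\label{back}
B_\rho(M^2J,J,M)\ll1+\frac{\delta(\rho,M)^{-6}}J+\sum_{A=2^j\le X}A^{-1/2}\,\frac{\nu_\rho(J/A,M)}{(X/A)^4}.
\end{equation}
\end{lemma}

\begin{proof}
A tuple counted by $\nu_\rho$ satisfies \eqref{polar} whenever $x,y$ are within $\ell$ of $x_\eta,x_{\tilde\eta}$. Since $\ell^{-4}=t^2X^4$, the first claim follows.

For $t=1$, the average count in \eqref{polar} is the energy of a measure. This measure is obtained by integrating, over the admissible $x$, unit masses at $(h\cdot x,k\cdot x)$. We split it according to $|\eta|$ and use the triangle inequality.

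There are $O(\delta(\rho,M)^{-3})$ pairs $(h,k)$ with $|\eta|\ll1/M$. The zero pair has energy $1$. The others have $k\ne0$, so each has energy $O(1/J)$ by \eqref{band}.

Now let $|\eta|\sim J/A\ge C/M$. By symmetry we may suppose that $\eta\cdot\n_x>0$. Then $x=x_\eta+O(A/X)$, and similarly for $y$. So the tuple satisfies \eqref{nu} for the parameters $(M^2J/A,J/A,M)$, up to constants. The measure of the possible $y$ is $O((A/X)^2)$. For each $y$, the measure of $x$ is $O(A/X^2)$ by \eqref{band}. This part therefore has energy $O(A^{-1}(A/X)^4\nu_\rho(J/A,M))$. Cauchy--Schwarz in $A$ gives \eqref{back}.
\end{proof}

Fix a sufficiently small absolute $\kappa\in(0,\gamma/100)$, and let $Y\asymp R^\kappa$ be a power of two. Let $\tau$ be sufficiently small in terms of $\kappa$ and $c_0$. Call $(J,M)$ \emph{admissible} if
\[
R^{1/4}Y^{-10}\le J,M\le R^{1/4}Y,\qquad J\le R^{3\tau}M.
\]
Write $(J',M')\prec_D(J,M)$ if $1\le M/M'\le J/J'\le D$.

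\begin{lemma}\label{primal}
Let $L\ge2$ be fixed, and let $R$ be large in terms of $L$. Let $(J,M)$ be admissible and $|I|\asymp R^{-\tau}$. Put $E=\{\rho\in I:\delta(\rho,M)\ge1/Y\}$. Then
\[
\int_EB_\rho(M^2J/L,J,M)\,d\rho\ll|I|+L^{-3/2}\sup K^{-1/20}\int_{E'}B_\rho(M'^2J',J',M')\,d\rho .
\]
The supremum is over $1\le K\le Y^4$ and $(J',M')\prec_{KL}(J,M)$. Here $E'=\{\rho\in3I:\delta(\rho,M')\ge Y^{-10}\}$. The implied constant does not depend on $L$.
\end{lemma}

\begin{proof}
The integral is a sum, over integer vectors, of the measure of the $(\rho,x,y)$ for which the vector lies in the box. If $x$ moves by $O(A\ell)$, where $A\ell\le1$, then $v$, $v_{\rm n}$ and $u$ change respectively by
\[
O(|q|A\ell),\qquad O(|v|A\ell+|q|A^2\ell^2),\qquad O(|p|A\ell).
\]
This yields four rules. In each row of the table, the measure for the box $(Q,J,M)$ under the stated condition is $\ll$ the stated factor times the measure for the new box.
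\[
\begin{array}{c|l|l|l}
&\text{condition}&\text{new box}&\text{factor}\\\hline
\rm(a)&|q|\le Q/A,\ |p|\le P/A,\ |v_{\rm t}|+|\tilde v_{\rm t}|\gg Q\ell&(Q/A,\ J/A,\ M)&A^{-1}\\
\rm(b)&|q|\le Q/A,\ |p|\gg P&(Q/A,\ J/A,\ M/A)&A^{-4}\\
\rm(c)&|q|\gg Q&(Q,\ J/A^2,\ M/A)&A^{-4}\\
\rm(d)&|q|\gg Q&(Q,\ J/A,\ M)&A^{-3/2}
\end{array}
\]

In (a)--(c) we keep $\rho$ fixed, and the vector stays in the new box when $x$ and $y$ move by $O(A\ell)$. In (b)--(d) the old box confines each of $x,y$ to a cap of radius $O(\ell)$. This proves (b) and (c).

In (a), suppose that $|v_{\rm t}|\gg Q\ell$. The function $x\mapsto v_{\rm n}$ then has gradient $\asymp Q\ell$ and second derivatives $O(Q/A)$. So the conditions $|v_{\rm n}|\le1/J$ and $|v_{\rm t}|\asymp Q\ell$ hold on a proportion $O(1/A)$ of any cap of radius $A\ell$. This proves (a).

In (d), the old box forces $\rho=r/q+O(P/Q)$, and moving $\rho$ in this range changes $u$ by $O(1/M)$. The vector is in the new box for all $|\rho-r/q|\le A^{-1/2}P/Q$, with $x$ and $y$ in caps of radius $A^{1/2}\ell$. The ratio of measures is $O(A^{1/2}A^{-2})$, which proves (d).

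Now put $t_j=2^{-j}/L$ and $Q_j=t_jM^2J$, with corresponding $P_j$. The zero vector contributes at most $|I|$. For $Q_j<1$ the inequalities defining the box $(Q_j,J,M)$ have no other integer solution. So every non-zero vector lies in the $j$th box but not in the next, for some $j\ll\log R$ with $Q_j\ge1$. In particular $\ell\le J^{-1/2}$, so all caps below are small.

Let $A\le Y$ be the largest power of two with $|q|\le Q_j/A$ and $|p|\le P_j/A$. If $A>1$, the vector fails to lie in the next box because of a tangential coordinate, and we apply (a). If $A=Y$, we stop. Otherwise let $A'\le\min(Y,t_j^{-1/2})$ be the largest power of two with $|q|\le Q_j/(AA')$. If $A'>1$, then $|p|>P_j/(2A)$, and we apply (b) with $A'$. If $A'=Y$, we stop.

Otherwise the current box has parameter $t'=t_jA'^2\le1$. Either $t'\asymp1$, or $|q|$ has the full size allowed by the box. If $t'<1/Y$, we apply (c) with $Y^{1/4}$ and stop. If $t'\ge1/Y$, we apply (d) with $1/t'$, a step that is not needed when $t'\asymp1$. In this last case we reach a critical box, with total factor
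\[
A^{-1}A'^{-4}t'^{3/2}=L^{-3/2}\,2^{-3j/2}(AA')^{-1}.
\]
Its parameters satisfy $(J',M')\prec_{KL}(J,M)$ with $K=2^jA\le Y^4$. The factors remain summable over $j,A,A'$ after multiplication by $K^{1/20}$.

Whenever we stopped, we had gained a factor $1/Y$, and the box had $t\le1$ and $(J',M')\prec_{Y^3}(J,M)$. We enlarge its first parameter to make it critical. These cases have total weight $O(Y^{-1}\log^3R)$, which is less than $L^{-3/2}(Y^4)^{-1/20}$.

Finally, $M/M'\le Y^2$ in all cases. Only (d) moves $\rho$, and it does so by $O(Y^{1/2}/M'^2)$. So the new $\rho$ lies in $E'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pC}]
Put
\[
\mathfrak n(J,M)=\sup_{|I|=R^{-\tau}}\frac1{|I|X^4}\int_I\nu_\rho(J,M)\,d\rho .
\]
For admissible $(J,M)$, \eqref{A1} gives $\mathfrak n(J,M)\ll R^{5\tau}$. It also shows that the $\rho$ with $\delta(\rho,M)<1/Y$ contribute only $O(R^{5\tau}(Y^{-1/36}+M^{-1/36}Y^6))=O(1)$.

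Let $L$ be a large constant. Suppose that $(2J,M)$ is admissible and that $J,M\ge R^{1/4}Y^{-2}$. Apply Proposition~\ref{pB} with $Q=M^2J$ and $Q_0=Q/L$. This gains a factor $L^{-c_0}$, and the error term contributes $O(1)$. By \eqref{energy} and the remark above, we may discard the $\rho$ with $\delta(\rho,M)<1/Y$ at a cost $O_L(1)$.

Next apply the first part of Lemma~\ref{dual}, then Lemma~\ref{primal}, and then \eqref{back}. The factors $L^{3/2}$ and $L^{-3/2}$ cancel. In \eqref{back} the second term is $O(1)$. The terms with $A>Y$ also contribute $O(1)$. Indeed, \eqref{A1} gives $O(R^{5\tau}Y^{-1/2})$ when $J/A\ge3$, and \eqref{A2} gives $O(Y^CJ^{-1/2})$ otherwise. We conclude that
\begin{equation}\label{rec}
\mathfrak n(J,M)\le C_L+CL^{-c_0}\sup K^{-1/20}\,\mathfrak n(J',M'),
\end{equation}
with $C$ independent of $L$. The supremum is over $1\le K\le Y^5$ and $(J',M')\prec_{4KL}(2J,M)$.

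Choose $L$ so large that $CL^{-c_0}K^{-1/20}\le\frac12(4KL)^{-c_0/2}$ for all $K\ge1$. Start with $(J,M)$ as in the proposition, and iterate \eqref{rec} until the product of the factors $4KL$ first exceeds $Y$. This takes $k\le1+\log Y/\log L$ steps. For large $L$ we have $2^{k+1}\le R^\tau$, so all pairs that arise are admissible. Therefore
\[
\mathfrak n(J,M)\le2C_L+O(Y^{-c_0/2}R^{5\tau})\ll1.\qedhere
\]
\end{proof}

\section{Pairs of nearby fractions}\label{s8}

\begin{proof}[Proof of \eqref{D1}]
If $t<1$, we decrease $J$ to $Q/M^2$. So, after reducing $\tau_1$, we may assume $t\ge1$. Integrate $\sum_{a,a'}\phi_0(J(qx-a))\phi_0(M(a'-ra/q))$ over $\Sigma$ and apply Poisson summation. This gives
\[
N_{J,M}(q,r)\ll\frac{tQ}M\bigg|\sum_{h,k}\hat\phi_0\Big(\frac kM\Big)\hat\phi_0\Big(\frac{qh-rk}{qJ}\Big)\hat\sigma(qh-rk)\bigg| .
\]
We show that the sum has square sum $O(|I|Q^2)$ over the pairs with $N_{J,M}(q,r)\ne0$. These pairs have $q/\gcd(q,r)\ge M$, so only $O(1)$ terms have $qh=rk$. Lemma~\ref{over} and \eqref{comb} deal with all other terms, except for the parallel $h,k$ under a smooth cutoff to $|qh-rk|\le10q$.

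Write these as $(h,k)=(bk_0,dk_0)$, with $b,d$ coprime and $0\le d\le M$. Put $j=qb-rd\ne0$. The case $d=0$ gives $O(1)$. For $d\ge1$ there are $O(1)$ values of $b$, and $k_0$ carries a smooth weight at a scale $Z\le M/d$. The sum over $k_0\ne0$ is $O(Z^2/|j|)$ by \eqref{sp}. It is also $O(1+Z|j|^{-1/2})$, by Poisson summation and \eqref{landau}. So it is always $O(Md^{-1}|j|^{-1/2})$.

The mean of $\sum_b1/|j|$ over $r$ modulo $q$ is $O(Q^{-1}\log Q)$. By Minkowski's inequality in $d$, these terms have mean square $O(M^2Q^{-1}\log^3R)=O(R^{-1/5})$ over each period. This suffices, since $|I|\ge R^{-\tau_1}$.
\end{proof}

For \eqref{D2} we need a standard property of Farey fractions.

\begin{lemma}\label{farey}
Let $E$ be an interval containing a reduced fraction with denominator $\sim G$. Then $3E$ contains $\gg G^2|E|$ reduced fractions with denominators in $[G,CG]$, where $C$ is absolute.
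\end{lemma}

\begin{proof}
We may assume $|E|\ge G^{-2}$. By Dirichlet's theorem, $E$ is covered by arcs of radius $1/(CGd)$ about reduced fractions with denominator $d\le CG$. A fraction with $d<G$ is at distance at least $1/(2Gd)$ from the given one. So if its arc meets $E$, then $d\ge1/(4G|E|)$ and the fraction lies in $3E$. There are $O(1+D^2|E|)$ such fractions with $d\sim D$. Their arcs therefore have total length $O(|E|/C)$, which is at most $|E|/2$ for large $C$. The rest of $E$ is covered by arcs of length at most $G^{-2}$.
\end{proof}

\begin{proof}[Proof of \eqref{D2}]
By \eqref{D1} we may assume that $A=M^3/Q$ is large. The left side counts pairs of vectors $(q,a,\tilde a),(r,a',\tilde a')\in\Z^7$. Group them by the rank two lattice that they generate.

Such a lattice has a basis $(g,gx_0,gy_0),(0,m,\tilde m)$, where $g=\gcd(q,r)$. Put $G=Q/g$. The first vector of the pair corresponds to a reduced fraction $\theta$ with denominator $q/g\sim G$, through
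\[
a/q=x_0+\theta m/g,\qquad\tilde a/q=y_0+\theta\tilde m/g .
\]
Since $0\le r<q$, the fraction determines the second vector up to two choices. Also $a'-(r/q)a=\pm gm/q$, and similarly for $\tilde m$. So $0<|m|,|\tilde m|\le2G/M$.

The fraction $\theta$ lies in the set where both displayed points are within $\Delta=1/(QM)$ of $\Sigma$. The signed distance to $\Sigma$ is convex, so this set has at most four components. A component $E$ contains $O(1+G^2|E|)$ of our fractions. Suppose it contains at least one.

By positive curvature, a segment within $\Delta$ of $\Sigma$ has length $O(\sqrt\Delta)$. Taylor's formula then shows that its $\sqrt A$-fold dilate is within $O(A\Delta)$ of $\Sigma$. Moreover, changing $\theta$ by $A/G^2$ moves both points by $O(A\Delta)$. So both points stay within $O(A\Delta)$ of $\Sigma$ on an interval about $E$ of length $\gg\sqrt A\,(|E|+G^{-2})$.

By Lemma~\ref{farey}, the same lattice therefore has $\gg\sqrt A\,(1+G^2|E|)$ bases that are counted by $N_{cM/A,\,M/2}(q,r)^2$ with $q\asymp Q$ and $0\le r<q$. These parameters have $t\asymp1$. After reducing $\tau_1$ once more, \eqref{D1} bounds the total number of such bases by $O(Q^4M^{-2})$. Hence the left side of \eqref{D2} is $O(A^{-1/2}Q^4M^{-2})$.
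\end{proof}

This proves Proposition~\ref{pD}, and with it Theorems~\ref{th1} and~\ref{th2}.

\end{document}
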